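\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\EE{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The heat equation with nonlinear multiplicative fractional noise:
the sharp threshold for pathwise uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional stochastic heat equation with a nonlinear
coefficient $\sigma$ in front of a Gaussian noise that is white in time and
fractional in space, with Hurst index $H\in(\frac14,1)$. We prove that pathwise
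uniqueness holds for all $\sigma$ of H\"older regularity $\gamma$ if and only if
$\gamma\geq\max\{\frac1{2H}-\frac14,\,1-\frac H2\}$. In particular, the equation
is well posed for all Lipschitz coefficients if and only if $H\geq\frac25$. For
space-time white noise, uniqueness holds at the critical exponent $\frac34$.
Both directions rest on an $L^1$ contraction inequality, combined with a damped
auxiliary equation for uniqueness and with an induction on scales for
non-uniqueness.
\end{abstract}

\noindent {\em MSC 2020:} 60H15; 60G22; 35A02

\smallskip

\noindent {\em Keywords:} fractional noise; stochastic heat equation; pathwise
uniqueness; H\"older coefficients; weak convergence

\section{Introduction}

This article deals with the stochastic heat equation
\begin{equation}
\left\{\begin{array}{l}
\displaystyle \frac{\partial u}{\partial t}(t,x)=\frac12\,
\frac{\partial^2u}{\partial x^2}(t,x)+\sigma(u(t,x))\dot W(t,x),
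\quad (t,x)\in\R_+\times\R,\\[2ex]
u(0,x)=u_0(x),\quad x\in\R.
\end{array}\right.\label{she}\tag{SHE}
\end{equation}
The noise is white in time and fractional in space, with index
$H\in(\frac14,1)$. That is, $W$ is a cylindrical Wiener process, relative to some
filtration $\{\F_t\}$, on the completion $\H$ of $C_0^\infty(\R)$ for the norm
\[
\|f\|_H^2=c_H\int_\R|\hat f(\xi)|^2|\xi|^{1-2H}d\xi,\qquad
c_H=\frac{\Gamma(2H+1)\sin(\pi H)}{2\pi},
\]
where $\hat f(\xi)=\int e^{-i\xi x}f(x)dx$. The function $u_0$ is deterministic,
bounded and $H$-H\"older continuous.

Let $G_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ and $P_tf=G_t*f$. A \emph{solution} of
\eqref{she} is a continuous adapted random field that satisfies the moment
condition \eqref{eq:class} below and, for every $(t,x)$,
\begin{equation}\label{eq:mild}
u(t,x)=P_tu_0(x)+\int_0^t\int_\R G_{t-s}(x-y)\sigma(u(s,y))W(ds,dy),
\quad\P\text{-a.s.}
\end{equation}

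Giordano, Jolis and Quer-Sardanyons \cite{GJQ} showed that, for $\sigma(a)=a$, the
law of the solution depends continuously on $H$. They kept to a linear
coefficient in order to include the rough case $H<\frac12$. In that case a more
basic question has remained open, namely whether a Lipschitz coefficient
determines the solution at all. Our aim is to find, for every $H$, the exact
regularity of $\sigma$ that uniqueness requires.

For $\gamma\in(0,1]$, let $\C^\gamma$ be the class of functions such that
\[
|\sigma(a)-\sigma(b)|\leq C\left(|a-b|^\gamma+|a-b|\right),\qquad a,b\in\R.
\]
For $\gamma\in(1,2]$, let $\C^\gamma$ consist of the functions whose derivative is
bounded and $(\gamma-1)$-H\"older continuous. These classes decrease with
$\gamma$, and $\C^1$ is the Lipschitz class. Define
\[
\gamma_H=\begin{cases}
\dfrac1{2H}-\dfrac14, & \frac14<H\leq\frac12,\\[2ex]
1-\dfrac H2, & \frac12\leq H<1.
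\end{cases}
\]
Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $H\in(\frac14,1)$ and $\gamma\in(0,2]$.
\begin{itemize}
\item[(a)] If $\gamma\geq\gamma_H$ and $\sigma\in\C^\gamma$, then \eqref{she} has
exactly one solution on any filtered probability space carrying $W$. This
solution is adapted to the filtration generated by $W$.
\item[(b)] If $\gamma<\gamma_H$, there exist $\sigma\in\C^\gamma$ and a filtered
probability space on which \eqref{she}, with $u_0=0$, has two different solutions
driven by the same noise. For $H\geq\frac12$ one can take $\sigma(a)=|a|^\gamma$.
For $H<\frac12$ one can take $\sigma$ bounded, with $\sigma\geq1$.
\end{itemize}
\end{theorem}

Since $\gamma_H\leq1$ exactly when $H\geq\frac25$, the question above has the
following answer.

\begin{corollary}
Pathwise uniqueness holds in \eqref{she} for all Lipschitz coefficients if and
only if $H\geq\frac25$. For $H<\frac25$, it fails for a bounded coefficient
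$\sigma\geq1$ with a bounded and H\"older continuous derivative.
\end{corollary}

Part (a) also extends the theorem of \cite{GJQ} on the heat equation.

\begin{corollary}\label{cor:cont}
Let $H_n\to H_0\in(\frac14,1)$, let $\sigma\in\C^{\gamma_{H_0}}$ and let $u_0$ be
constant. Then any solutions $u^{H_n}$ with indices $H_n$ converge in law to the
solution $u^{H_0}$, for the topology of uniform convergence on compact sets.
\end{corollary}

Let us compare Theorem \ref{thm:main} with earlier work. For
$H\in(\frac14,\frac12)$, Balan, Jolis and Quer-Sardanyons \cite{BJQ} solved the
equation with affine $\sigma$. Hu, Huang, L\^e, Nualart and Tindel \cite{HHLNT}
proved pathwise uniqueness when $\sigma(0)=0$ and $\sigma'$ is Lipschitz. Hu and
Wang \cite{HW} removed the condition $\sigma(0)=0$, still with a Lipschitz-type
assumption on $\sigma'$. In our scale these results correspond to $\gamma=2$.

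For $H=\frac12$, Mytnik and Perkins \cite{MP} proved uniqueness when
$\gamma>\frac34$, and Mueller, Mytnik and Perkins \cite{MMP} disproved it when
$\gamma<\frac34$. For $H>\frac12$, Rippl and Sturm \cite{RS}, improving on
\cite{MPS}, proved uniqueness when $\gamma>1-\frac H2$. To the best of our
knowledge, three parts of Theorem \ref{thm:main} are new: the threshold in the
rough case, in both directions; the critical case $\gamma=\gamma_H$ for every $H$,
including white noise; and the sharpness of $1-\frac H2$ for $H>\frac12$. Our
proofs do not use the results of \cite{MP,MMP,RS}. As in \cite{MMP}, the solutions
in (b) are allowed to change sign, and we make no claim on uniqueness among
non-negative solutions when $\gamma<\gamma_H$.

The following heuristic explains the exponent in the rough case. Throughout the
paper, we put
\[
\theta=\frac1{2H}-1.
\]
Suppose that two solutions differ by about $\eps$. Each of them moves by $\eps$
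over a distance $\eps^{1/H}$, so $\sigma(u)-\sigma(v)$ may oscillate by
$\eps^\gamma$ at that scale. On larger scales, the product of these oscillations
with $\dot W$ acts as a white noise of size $\eps^{\gamma-\theta}$. The condition
$\gamma\geq\gamma_H$ is then the white noise condition
$\gamma-\theta\geq\frac34$. A related creation of white noise from rougher noise
was found by Hairer \cite{Hairer} and by Dareiotis and Gerencs\'er \cite{DG}.

To prove (a), we follow $u-v$ by an auxiliary process which has a Lipschitz noise
coefficient and is pulled towards $u-v$ by a strong drift. This device comes from
the generalized couplings of Kulik and Scheutzow \cite{KS}. Han \cite{Han} used
it, with Girsanov's theorem, to get uniqueness in law for white noise,
non-degenerate $\sigma$ and $\gamma>\frac34$. We measure the effect of the drift
by an $L^1$ inequality instead. That inequality does not involve the Lipschitz
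constant, and it gives a pathwise conclusion.

To prove (b), we borrow from \cite{MMP} the idea of injecting positive and
negative mass at rates that cancel in the limit. Their analysis of individual
clusters is replaced by an induction on space-time boxes: the expected absolute
value of the mass produced in a box is almost additive when the box is cut in
two. In the rough case $\sigma$ is a Weierstrass function, in the spirit of
Barlow's example \cite{Barlow} for ordinary stochastic equations.

Section \ref{sec:prel} contains moment bounds, the $L^1$ inequality and a
compactness lemma. Part (a) and Corollary \ref{cor:cont} are proved in Section
\ref{sec:uniq}, and part (b) in Section \ref{sec:nonuniq}. Four deterministic
lemmas are left to the Appendix.

\section{Preliminaries}\label{sec:prel}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\|\cdot\|_{L^p}$ for that of
$L^p(\R)$, and $\delta_hf(x)=f(x+h)-f(x)$. For a random field, $\delta_h$ acts on
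the space variable. We also set $\hat\gamma=\gamma\wedge1$. Constants $C,c>0$ may
change from line to line, and may depend on $H$, $\sigma$, $u_0$, the order of the
moments and a time horizon $T$.

\subsection{Stochastic integrals and moment bounds}

For predictable $F$ with $\EE\int_0^T\|F(s)\|_H^2ds<\infty$, the integral
$\int_0^t\int_\R F\,dW$ is a continuous martingale with bracket
$\int_0^t\|F(s)\|_H^2ds$. We have $\|f\|_{1/2}=\|f\|_{L^2}$ for $H=\frac12$, and
otherwise (see \cite[Prop.~2.8]{BJQ} for the first line)
\[
\|f\|_H^2=\begin{cases}
\frac{H(1-2H)}2\iint|\delta_hf(x)|^2|h|^{2H-2}dh\,dx, & H<\frac12,\\[1ex]
H(2H-1)\iint f(x)f(y)|x-y|^{2H-2}dx\,dy, & H>\frac12.
\end{cases}
\]
In order to treat all cases together, define
\[
Df(x)=\Big(\int_{|h|\leq1}|\delta_hf(x)|^2|h|^{2H-2}dh\Big)^{1/2}
\quad\text{if }H<\tfrac12,\qquad Df=0\quad\text{if }H\geq\tfrac12.
\]
Let $\Lambda k=k^2+(Dk)^2$ if $H\leq\frac12$, and
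$\Lambda k=|k|\,(|k|*|\cdot|^{2H-2})$ if $H>\frac12$. Then
\begin{equation}\label{eq:prod}
\|kF\|_H^2\leq C\int_\R\left(\Lambda k\cdot F^2+k^2(DF)^2\right)dx.
\end{equation}
For $H<\frac12$, this follows from
$\delta_h(kF)=k\,\delta_hF+F(\cdot+h)\,\delta_hk$, the region $|h|>1$ contributing
at most $C\|kF\|_{L^2}^2$. For $H>\frac12$, use $2|F(x)F(y)|\leq F(x)^2+F(y)^2$.
By the Burkholder-Davis-Gundy and Minkowski inequalities, for deterministic $k$
and $p\geq2$,
\begin{equation}\label{eq:bdg}
\Big\|\int_0^t\!\int_\R k_sF\,dW\Big\|_p^2\leq C\int_0^t\!\int_\R
\left(\Lambda k_s(y)\|F(s,y)\|_p^2+k_s(y)^2\|DF(s,y)\|_p^2\right)dy\,ds.
\end{equation}

Put $[F(s)]_p=\sup_y(\|F(s,y)\|_p+\|DF(s,y)\|_p)$. The moment condition in the
definition of a solution is
\begin{equation}\label{eq:class}
\sup_{s\leq T}\,[\sigma(u(s))]_p<\infty\qquad\text{for all }p\geq2,\ T>0.
\end{equation}
We will also use the equation \emph{with forcing} $\phi$, where $\phi$ is
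deterministic and $|\phi|\leq1$. It is obtained by adding
\[
\G\phi(t,x)=\int_0^tP_{t-s}\phi(s)(x)\,ds
\]
to the right-hand side of \eqref{eq:mild}. By \eqref{eq:bdg}, \eqref{eq:class} and
Lemma \ref{lem:kernel}, any solution, forced or not, satisfies on $[0,T]\times\R$
\begin{equation}\label{eq:holder}
\|u(t,x)\|_p\leq C,\qquad
\|u(t,x)-u(t',x')\|_p\leq C\big(|t-t'|^{1/2}+|x-x'|\big)^H.
\end{equation}

\subsection{Regularized noise and the $L^1$ inequality}

Fix an even probability density $\kappa\in C_0^\infty(-1,1)$, and let
$\kappa_\eps=\eps^{-1}\kappa(\cdot/\eps)$. Define the noise $W_n$ by
$\int F\,dW_n=\int(F*\kappa_{1/n})\,dW$. We have
\begin{equation}\label{eq:Wn}
\|f*\kappa_{1/n}\|_H\leq\|f\|_H,\qquad\|f*\kappa_{1/n}\|_H\leq C_n\|f\|_{L^1},
\end{equation}
and $f*\kappa_{1/n}\to f$ in $\H$. By the first inequality, \eqref{eq:bdg} holds
for $W_n$, uniformly in $n$. By the second one, the usual Picard iteration solves
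any equation driven by $W_n$ whose coefficients are predictable, are Lipschitz in
the unknown with a deterministic constant, and have bounded moments at $0$. The
solution is unique and satisfies \eqref{eq:holder}, with a constant that depends
on $n$ and on the coefficients.

The next lemma is a form of the classical comparison argument. Its conclusion
involves neither $n$ nor the constant $C_F$.

\begin{lemma}\label{lem:kato}
Suppose that $y$ satisfies \eqref{eq:holder} and
\[
y(t,x)=\G b(t,x)+\int_0^t\int_\R G_{t-s}(x-x')F(s,x')W_n(ds,dx'),
\]
where $b,F$ are predictable, $b$ has bounded second moments, and $|F|\leq C_F|y|$
for a constant $C_F$. Then, for $s\leq t$,
\[
\EE[y(t,x)^+|\F_s]\leq P_{t-s}\big(y(s)^+\big)(x)
+\int_s^tP_{t-r}\EE[b(r)^+|\F_s](x)\,dr.
\]
\end{lemma}

\begin{proof}
For $\delta,\nu>0$, let $y^\delta=P_\delta y$ and
$\Psi(a)=\frac12(a+\sqrt{a^2+\nu^2})$. At each point $x$, $y^\delta$ is a
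semimartingale with drift $\frac12\partial_x^2y^\delta+P_\delta b$. By
\eqref{eq:Wn}, its bracket grows at rate at most $C'(P_\delta|y|)^2$, where
$C'=C_n^2C_F^2$. We have $0\leq\Psi'\leq1$ and, by convexity,
$\Psi'(y^\delta)\partial_x^2y^\delta\leq\partial_x^2\Psi(y^\delta)$. It\^o's
formula for $r\mapsto P_{t-r}\Psi(y^\delta(r))(x)$ therefore gives
\begin{align*}
\EE[\Psi(y^\delta(t,x))|\F_s]\leq{}&P_{t-s}\Psi(y^\delta(s))(x)\\
&+\int_s^tP_{t-r}\EE\big[P_\delta b(r)^+
+C'\Psi''(y^\delta(r))(P_\delta|y(r)|)^2\,\big|\,\F_s\big](x)\,dr.
\end{align*}
Since $\Psi''$ is bounded, \eqref{eq:holder} allows us to let $\delta\to0$. The
term containing $C'$ becomes $C'\Psi''(y)y^2\leq C'\nu$. Now let $\nu\to0$.
\end{proof}

\subsection{Weak limits of solutions}

For $\sigma\in\C^\gamma$, set $\sigma_\eps=\sigma*\kappa_\eps$ and
$\sigma^n=\sigma_{1/n}-\sigma_{1/n}(0)+\sigma(0)$. The functions $\sigma^n$ are
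Lipschitz, belong to $\C^\gamma$ with a common constant, and converge uniformly
to $\sigma$. In statements about convergence in law, we identify $W$ with the
processes $t\mapsto\int_0^t\int\psi\,dW$, where $\psi$ runs over a countable dense
set of test functions.

\begin{lemma}\label{lem:compact}
Let $\sigma\in\C^\gamma$ with $\hat\gamma>\theta$. Let $\phi_n,\phi$ be forcings
with $\G\phi_n\to\G\phi$ pointwise. Suppose that $u_n$ solves the equation with
forcing $\phi_n$, either for the pair $(\sigma^n,W_n)$ or for the pair
$(\sigma,W)$. Then:
\begin{itemize}
\item[(i)] \eqref{eq:holder} holds for $u_n$, with a constant independent of $n$
and of the forcings.
\item[(ii)] Along a subsequence, $(W,u_n)$ converges in law to a pair $(W,u)$,
where $u$ solves the equation with forcing $\phi$ for $(\sigma,W)$.
\end{itemize}
Countably many such sequences driven by the same noise converge jointly along a
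subsequence. Their limits are solutions for the filtration that they generate
together with $W$.
\end{lemma}

\begin{proof}
Since $H\theta=\frac12-H$, there is $\beta\in(0,H)$ with
$\beta\hat\gamma>\frac12-H$. The function
\[
N(t)=\sup_x\|u_n(t,x)\|_p+\sup_{x,\;0<|h|\leq1}|h|^{-\beta}\|\delta_hu_n(t,x)\|_p
\]
is bounded on $[0,T]$ for each $n$. Let $F_n$ be $\sigma^n(u_n)$ or $\sigma(u_n)$,
according to the case. The choice of $\beta$ gives $[F_n(t)]_p\leq C(1+N(t))$.
By \eqref{eq:bdg}, Lemma \ref{lem:kernel} and the inequality
$1\wedge(h^2/s)\leq|h|^{2\beta}s^{-\beta}$,
\[
N(t)^2\leq C+C\int_0^t(t-s)^{H-\beta-1}N(s)^2ds.
\]
Gr\"onwall's lemma for integrable kernels bounds $N$, and hence $[F_n(t)]_p$,
uniformly in $n$. This proves (i).

Tightness follows from Kolmogorov's criterion. By Skorohod's theorem, we may
assume that the convergence is almost sure along a subsequence. The limit
satisfies \eqref{eq:holder}, hence \eqref{eq:class}. Fix $(t,x)$. For $s\leq t$,
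\[
M^n_s=P_{t-s}\big(u_n(s)-\G\phi_n(s)\big)(x)-P_tu_0(x)
\]
is the stochastic integral over $[0,s]$ of $g_n(r)=G_{t-r}(x-\cdot)F_n(r)$,
convolved with $\kappa_{1/n}$ in the first case. Let
$g(r)=G_{t-r}(x-\cdot)\sigma(u(r))$. At each point, $F_n-\sigma(u)\to0$ in
$L^p(\Omega)$, and $\|\delta_h(F_n-\sigma(u))\|_p\leq C|h|^{H\hat\gamma}$ for
$|h|\leq1$. By \eqref{eq:prod} and dominated convergence,
$\EE\int_0^t\|g_n-g\|_H^2dr\to0$.

The uniform moment bounds let us pass to the limit in the martingale identities,
tested against bounded continuous functions of the past of all the processes.
Thus $W$ is a Wiener process for the joint filtration, and $M=\lim M^n$ is a
martingale. Its bracket is $\int\|g\|_H^2dr$, and its covariation with
$\int\psi\,dW$ is $\int\langle g,\psi\rangle_Hdr$. It follows that
$M-\int g\,dW$ has zero bracket. Taking $s=t$ gives the mild equation.
\end{proof}

\section{Pathwise uniqueness}\label{sec:uniq}

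Since the classes $\C^\gamma$ are nested, we take $\gamma=\gamma_H$ in this
section. Then $\hat\gamma\geq1-\frac H2$ and $\hat\gamma>\theta$. If $H<\frac12$,
we also have $\gamma-\theta=\frac34$.

\begin{proposition}\label{prop:uniq}
Let $\sigma\in\C^{\gamma_H}$. Two solutions of \eqref{she} with the same
filtration, noise and initial condition are indistinguishable.
\end{proposition}

Before giving the proof, we estimate a damped stochastic convolution. Fix $T$.
Let $\mathfrak m$ be the finite measure $e^{-|x|}dt\,dx\,d\P$ on
$[0,T]\times\R\times\Omega$, and let $\|\cdot\|_*$ be the norm of
$L^2(\mathfrak m)$. For $\lambda\geq1$, define
\[
\|F\|_{*,\lambda}=\|F\|_*+\lambda^{\frac H2-\frac14}\|DF\|_*
\]
and
\[
S_\lambda F(t,x)=\int_0^t\int_\R e^{-\lambda(t-s)}G_{t-s}(x-y)F(s,y)W(ds,dy).
\]
We write $S^n_\lambda$ when $W$ is replaced by $W_n$.

\begin{lemma}\label{lem:damped}
If $F$ is predictable and $\|F\|_{*,\lambda}<\infty$, then
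\[
\|S^n_\lambda F\|_{*,\lambda}\leq C\lambda^{-H/2}\|F\|_{*,\lambda},
\]
with $C$ independent of $n$ and $\lambda$. Moreover,
$\|S_\lambda F-S_\lambda^nF\|_{*,\lambda}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By the isometry, \eqref{eq:prod}, Lemma \ref{lem:kernel} and the inequality
$e^{-|x|}\leq e^{|x-y|}e^{-|y|}$,
\begin{align*}
\|S^n_\lambda F\|_*^2&\leq C\int_0^Te^{-2\lambda s}
\left(s^{H-1}\|F\|_*^2+s^{-1/2}\|DF\|_*^2\right)ds\\
&\leq C\left(\lambda^{-H}\|F\|_*^2+\lambda^{-1/2}\|DF\|_*^2\right).
\end{align*}
Let $H<\frac12$. The bound for $\|\delta_hS_\lambda^nF\|_*^2$ has the extra factor
$1\wedge(h^2/s)$ inside the integral. Integrating this factor against
$|h|^{2H-2}dh$ gives $Cs^{H-1/2}$. Since $2H-\frac32>-1$,
\[
\|DS^n_\lambda F\|_*^2\leq C\lambda^{\frac12-H}
\left(\lambda^{-H}\|F\|_*^2+\lambda^{-1/2}\|DF\|_*^2\right).
\]
This proves the inequality. The last assertion follows by dominated convergence
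in the same integrals.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniq}]
Let $u,v$ be the solutions, $w=u-v$ and $f=\sigma(u)-\sigma(v)$. We use three
parameters, $K\geq1$, $\eps\in(0,1)$ and $n$, which will be chosen in this order.
We put $\lambda=K/\eps$. The constants below depend on none of these.

\smallskip

\noindent{\it Step 1: The auxiliary process.} Let $r_\eps=\sigma-\sigma_\eps$,
$R=r_\eps(u)-r_\eps(v)$ and $\chi(a)=(1-|a|)^+$. Let $y$ be the solution of
\[
\frac{\partial y}{\partial t}=\frac12\frac{\partial^2y}{\partial x^2}
+\lambda(w-y)
+\Big[\sigma_\eps(v+y)-\sigma_\eps(v)+R\,\big(1-\chi(y/\eps)\big)\Big]\dot W_n,
\qquad y(0)=0.
\]
By Lemma \ref{lem:moll}, the noise coefficient is Lipschitz in $y$ with a
deterministic constant, and it vanishes at $y=0$. Put $z=w-y$. Lemma
\ref{lem:kato}, applied to $y$ and $-y$, gives $\EE|y|\leq\lambda\,\G(\EE|z|)$.
Therefore
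\begin{equation}\label{eq:wL1}
\int|w|\,d\mathfrak m\leq C(1+\lambda)\|z\|_*\leq CK\zeta,
\qquad\text{where }\zeta=\eps^{-1}\|z\|_{*,\lambda}.
\end{equation}
Note that $\zeta<\infty$, because $w$ and $y$ satisfy \eqref{eq:holder}.

Subtracting the equations for $w$ and $y$, and absorbing the drift $-\lambda z$
in the semigroup, we get
\begin{equation}\label{eq:z}
z=S_\lambda^nF+(S_\lambda f-S_\lambda^nf),\qquad
F=\sigma_\eps(u)-\sigma_\eps(u-z)+R\,\chi\Big(\frac{w-z}\eps\Big).
\end{equation}

\noindent{\it Step 2: The size of $F$.} The last term of $F$ vanishes if $w=0$ or
$|w-z|\geq\eps$. Hence it vanishes outside the set
\[
A=\{0<|w|\leq2\eps\}\cup\{|z|\geq\eps\}.
\]
Let $\pi_\eps=\|1_{\{0<|w|\leq2\eps\}}\|_*$ and $X=\zeta+\pi_\eps$, so that
$\|1_A\|_*\leq X$. The number $\pi_\eps$ does not depend on $K$ or $n$, and it tends
to $0$ with $\eps$ by dominated convergence. This is what allows us to reach the
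critical exponent. By \eqref{eq:moll1},
\begin{equation}\label{eq:F}
\|F\|_*\leq C\eps^{\hat\gamma-1}\|z\|_*+C\eps^\gamma\|1_A\|_*
\leq C\eps^{\hat\gamma}X.
\end{equation}

\noindent{\it Step 3: The increments of $F$.} This step is needed only if
$H<\frac12$. Let $\nu=\min\{\frac18,\theta,\hat\gamma-\theta\}>0$, and let $\beta$ be
either of the numbers $\theta\pm\nu$. Then $0\leq\beta\leq\hat\gamma$ and
$\frac78+\beta\geq\gamma$. For $|h|\leq1$, put $U_h=|\delta_hu|+|\delta_hv|$.

In $\sigma_\eps(u)-\sigma_\eps(u-z)$, we first move $u$ from $x$ to $x+h$ and apply
\eqref{eq:moll2} with $\alpha=\frac78$. We then move $z$ and apply the bound on
$\sigma_\eps'$. As for the last term of $F$, \eqref{eq:moll1} bounds its increment
by
\[
C\eps^\gamma\big(1\wedge(U_h/\eps)\big)^{\hat\gamma}+C\eps^{\gamma-1}|\delta_hz|,
\]
and the increment is zero unless $x$ or $x+h$ belongs to $A$. Altogether,
\[
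|\delta_hF|\leq C\eps^{\hat\gamma-1}|\delta_hz|
+C\eps^\gamma\Big(\Big|\frac z\eps\Big|^{7/8}+1_A+1_A(\cdot+h)\Big)
\Big(\frac{U_h}\eps\Big)^\beta(1+U_h).
\]
The sum in parentheses has norm at most $CX^{7/8}$ in $L^{16/7}(\mathfrak m)$. By
\eqref{eq:holder}, the product of the last two factors has norm at most
$C(|h|^H/\eps)^\beta$ in $L^{16}(\mathfrak m)$. H\"older's inequality yields
\[
\|\delta_hF\|_*\leq C\eps^{\hat\gamma-1}\|\delta_hz\|_*
+C\eps^\gamma X^{7/8}\big(|h|^H/\eps\big)^\beta.
\]
Take $\beta=\theta+\nu$ when $|h|^H\leq\eps$, and $\beta=\theta-\nu$ otherwise.
Since $2H-2=-1-2H\theta$, this choice gives
\[
\int_\R\big(|h|^H/\eps\big)^{2\beta}|h|^{2H-2}dh=C\eps^{-2\theta}.
\]
Recalling that $\gamma-\theta=\frac34$, we obtain
\begin{equation}\label{eq:DF}
\|DF\|_*\leq C\eps^{\hat\gamma-1}\|Dz\|_*+C\eps^{3/4}X^{7/8}.
\end{equation}

\noindent{\it Step 4: Conclusion.} We have
$\lambda^{-H/2}\eps^{\hat\gamma-1}\leq K^{-H/2}$, because
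$\hat\gamma\geq1-\frac H2$. Lemma \ref{lem:damped} and
\eqref{eq:z}--\eqref{eq:DF} thus imply, for every $H$,
\[
X\leq CK^{-H/2}X+CK^{-1/4}X^{7/8}+\pi_\eps
+\eps^{-1}\|S_\lambda f-S_\lambda^nf\|_{*,\lambda}.
\]
Let $K$ be so large that $CK^{-H/2}\leq\frac12$. Choose $\eps$, and then $n$, so
that each of the last two terms is at most $K^{-2}$. Since $X$ is finite, Young's
inequality gives $X\leq CK^{-2}$. By \eqref{eq:wL1},
$\int|w|\,d\mathfrak m\leq C/K$. As $K$ and $T$ are arbitrary and $w$ is continuous,
$w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Only existence remains. Let $u_n$ solve the equation for $(\sigma^n,W_n)$; it is
adapted to the filtration of $W$. By Lemma \ref{lem:compact} and Proposition
\ref{prop:uniq}, any two subsequences of $\{u_n\}$ have further subsequences that
converge jointly to a law carried by the diagonal. This property implies
convergence in probability \cite[Lem.~1.1]{GK}. The limit is a solution by the
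proof of Lemma \ref{lem:compact}. Its law is the limit of the laws of the $u_n$,
so it does not depend on the probability space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Choose $\frac14<H_-<H_0<H_+<1$ with $\gamma_{H_0}\wedge1>\frac1{2H_-}-1$. For large
$n$,
\[
c_{H_n}|\xi|^{1-2H_n}\leq C\left(|\xi|^{1-2H_-}+|\xi|^{1-2H_+}\right).
\]
Hence \eqref{eq:prod} and \eqref{eq:bdg} hold for $H_n$, uniformly in $n$, if the
right-hand side is replaced by the sum of those for $H_-$ and $H_+$. The proof of
Lemma \ref{lem:compact}(i) then gives \eqref{eq:holder} with exponent $H_-$,
uniformly in $n$. The spectral densities converge pointwise, so the brackets in
the proof of (ii) converge by dominated convergence. Every limit point thus solves
the equation with index $H_0$, and the law of that solution is unique.
\end{proof}

\section{Non-uniqueness}\label{sec:nonuniq}

We now prove Theorem \ref{thm:main}(b). Let $u_0=0$ and $\gamma<\gamma_H$. If
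$H\geq\frac12$, take $\sigma(a)=|a|^\gamma$. If $H<\frac12$, we may increase $\gamma$
so that $\gamma\neq1$ and
\[
\bar\gamma:=\gamma-\theta\in\left(\tfrac12,\tfrac34\right),
\]
and we take the Weierstrass function
\begin{equation}\label{eq:weier}
\sigma(a)=1+\sum_{j\geq0}2^{-j\gamma}\big(1+\cos(2^ja)\big).
\end{equation}
In both cases, $\sigma\in\C^\gamma$ and $\hat\gamma>\theta$.

\subsection{An ordered family of solutions}

A \emph{box} is a product $B=[t_0,t_B)\times I\subset[1,2]\times[0,1]$ of two
dyadic intervals, and $|B|$ denotes its area. We consider the countable family of
forcings with values in $\{-1,0,1\}$ that are finite linear combinations of
indicators of boxes. Solve the equation for $(\sigma^n,W_n)$ with each of them,
and apply Lemma \ref{lem:compact}. We obtain solutions $u^\phi$ on one filtered
space, with one noise, which satisfy \eqref{eq:holder} uniformly in $\phi$. We
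write $v=u^0$. If $H\geq\frac12$, then $v=0$, because $\sigma^n(0)=0$.

Lemma \ref{lem:kato} applies to the differences of the approximations. Its
conclusion passes to the limit when it is tested against non-negative bounded
continuous functions of the past. Consequently, $u^\phi\leq u^{\phi'}$ whenever
$\phi\leq\phi'$. Moreover, for all $\phi,\phi'$ and $s\leq t$,
\begin{gather}
\EE|u^\phi(t,x)-u^{\phi'}(t,x)|\leq\G|\phi-\phi'|(t,x),\label{eq:c1}\\
\EE\big[\|u^\phi(t)-u^{\phi'}(t)\|_{L^1}\big|\F_s\big]
\leq\|u^\phi(s)-u^{\phi'}(s)\|_{L^1}
+\int_s^t\|\phi(r)-\phi'(r)\|_{L^1}dr.\label{eq:c2}
\end{gather}

Let $w=u^\phi-v$ and $f=\sigma(u^\phi)-\sigma(v)$. By \eqref{eq:c1}, $\EE|w(t,x)|$
has Gaussian decay in $x$. By interpolation with \eqref{eq:holder}, so do
$\|f(t,x)\|_2$ and $\|Df(t,x)\|_2$. We may therefore integrate the mild equation
in $x$:
\begin{equation}\label{eq:mass}
\int_\R w(t,x)\,dx=\int_0^t\int_\R\phi\,dx\,ds+\int_0^t\int_\R f\,dW.
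\end{equation}
The last term is a square integrable martingale.

In the rough case, we also need to know that $v$ is very rarely flat. We write
$\osc(g;J)=\sup_Jg-\inf_Jg$.

\begin{lemma}\label{lem:osc}
Let $H<\frac12$ and $c_1=\frac14(\frac12-H)$. For every integer $M\geq2$, all
$t\in[1,2]$, $x\in\R$, $h\in(0,1]$ and $r>0$,
\[
\P\big(\osc(v(t);[x,x+h])\leq rh^H\big)\leq C_M\left(r^M+(h^{c_1}/r)^M\right).
\]
\end{lemma}

\begin{proof}
Let $Z(t,x)=\int_0^t\int G_{t-s}(x-y)W(ds,dy)$. We claim that, for $0<h'\leq h$,
\begin{equation}\label{eq:lin}
\big\|\delta_{h'}v(t,x)-\sigma(v(t-h,x))\,\delta_{h'}Z(t,x)\big\|_M\leq Ch^{H+c_1}.
\end{equation}
Split both stochastic integrals at time $t-h$, and recall that $\sigma$ is bounded.
By \eqref{eq:bdg} and Lemma \ref{lem:kernel}, each of the earlier parts has squared
norm at most $Ch^2\int_h^2s^{H-2}ds\leq Ch^{1+H}$.

The later parts combine into one integral, with kernel $k_s=\delta_{h'}G_s$ and
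integrand $F(s,y)=\sigma(v(s,y))-\sigma(v(t-h,x))$. Put $b=2c_1<H\hat\gamma$. Then
$[F(s)]_M\leq C$ and $\|F(s,y)\|_M\leq C(\sqrt h+|y-x|)^b$. By \eqref{eq:bdg}, the
squared norm of this integral is at most
\begin{equation}\label{eq:lin2}
C\int_0^h\int_\R\left(k_s(y)^2+(Dk_s(y))^2(\sqrt h+|y|)^{2b}\right)dy\,ds.
\end{equation}
Since $2b<1-2H$, the integral
$\iint_{\R^2}|\delta_ag(y)|^2|a|^{2H-2}(1+|y|)^{2b}da\,dy$ is finite for $g=G_1$ and
$g=G_1'$. By scaling, for $s\leq h$ and $j=0,1$,
\[
\int_\R(D\partial_y^jG_s(y))^2(\sqrt h+|y|)^{2b}dy\leq Ch^bs^{H-1-j}.
\]
Translations by at most $h$ change the weight by a bounded factor. So the
corresponding integral for $k_s$ is at most $Ch^bs^{H-1}(1\wedge(h^2/s))$. Hence
\eqref{eq:lin2} is at most $C(h+h^{2H+b})$, and \eqref{eq:lin} follows.

Next, let $\xi_j=h^{-H}\delta_{jh/M}Z(t,x)$ for $j=1,\dots,M$. Since $t/h^2\geq1$,
\[
\EE\Big|\sum_ja_j\xi_j\Big|^2\geq c_H\int_\R\Big|\sum_ja_j(e^{ij\xi/M}-1)\Big|^2
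\frac{1-e^{-\xi^2}}{|\xi|^{1+2H}}\,d\xi\geq c_M\sum_ja_j^2.
\]
Thus the Gaussian vector $(\xi_j)$ has a density bounded by $C_M$. Suppose that the
oscillation is at most $rh^H$. As $\sigma\geq1$, either $|\xi_j|\leq2r$ for all $j$,
or the difference in \eqref{eq:lin} exceeds $rh^H$ in absolute value for some
$h'=jh/M$. The density bound and Markov's inequality give the two terms in the
statement.
\end{proof}

\subsection{Extinction in one box}

We fix $\eta>0$ with $11\eta\leq\gamma_H-\gamma$. If $H<\frac12$, we also require
$\eta\leq c_1/16$, which implies $\eta\leq H/8$. Given a box
$B=[t_0,t_B)\times I$, we write
\[
\tau=t_B-t_0,\qquad L=\tau^{-\eta}.
\]
The box is \emph{admissible} if $\frac12L\sqrt\tau\leq|I|\leq2L\sqrt\tau$. Its area
is then of order $L\tau^{3/2}$. The next result says that, with high probability,
the noise destroys almost all the mass injected in such a box.

\begin{proposition}\label{prop:ext}
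There is $C$ such that, for every admissible box $B$ and every forcing $\phi$ that
vanishes outside $B$,
\[
\EE\left[\|u^\phi(t_B)-v(t_B)\|_{L^1}\wedge|B|\right]\leq C|B|/L.
\]
\end{proposition}

\begin{proof}
We may assume that $\tau$ is small. Let $w$ and $f$ be as in \eqref{eq:mass}; both
vanish up to time $t_0$. Let $I^*$ be the interval with the same center as $I$ and
three times its length, and let $B^*=[t_0,t_B]\times I^*$. By \eqref{eq:c1}, for
$t\leq t_B$,
\begin{equation}\label{eq:tail}
\EE\|w(t)\|_{L^1}\leq|B|,\qquad
\EE\int_{\R\setminus I^*}|w(t,x)|\,dx\leq2|B|e^{-L^2/8}.
\end{equation}

\noindent{\it Step 1: Reduction.} Let $N$ be the martingale in \eqref{eq:mass},
$N^*=\sup_{t\leq t_B}|N_t|$, and
\[
\Omega_0=\Big\{\int_{t_0}^{t_B}\|f(t)\|_H^2dt\leq L^2|B|^2\Big\}.
\]
Since $\EE|N_{t_B}|\leq2|B|$, Doob's inequality gives $\P(N^*\geq r)\leq2|B|/r$ for
all $r>0$. Stopping $|N|$ at the level $r=L|B|$, we get
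\[
\P(\Omega_0^c)\leq\P(N^*\geq r)+r^{-2}\EE[(N^*\wedge r)^2]\leq6/L.
\]
Put $a=\tau/L^2$. In Steps 2 and 3 we will prove that
\begin{equation}\label{eq:claim}
\EE\Big[1_{\Omega_0}\int_{B^*}|w|1_{\{|w|>a\}}\,dx\,dt\Big]\leq Ca|B|.
\end{equation}
The same bound then holds without the indicator of $\{|w|>a\}$. By \eqref{eq:c2}
and Jensen's inequality, for $t\in[t_B-\tau/L,t_B]$,
\[
\EE\big[\|w(t_B)\|_{L^1}\wedge|B|\big]
\leq\EE\big[\|w(t)\|_{L^1}\wedge|B|\big]+\frac{|B|}L
\leq\EE\Big[1_{\Omega_0}\int_{I^*}|w(t,x)|dx\Big]+\frac{C|B|}L.
\]
The average of the last expectation over these $t$ is at most
$C(L/\tau)a|B|=C|B|/L$. So \eqref{eq:claim} implies the proposition.

In what follows, $S$ is the first time at which $\int_{t_0}^t\|f\|_H^2$ exceeds
$L^2|B|^2$, or $t_B$ if this is smaller. On $\Omega_0$ we have $w=\G\phi+\tilde w$ up
to time $t_B$, where $\tilde w$ is the stochastic convolution of $f1_{[t_0,S]}$.

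\smallskip

\noindent{\it Step 2: The case $H\geq\frac12$.} Here $f=|w|^\gamma\geq0$, and the
covariance of the noise is non-negative. This gives
\[
\int_\R\|G_s(x-\cdot)f\|_H^2dx\leq G_{2s}(0)\|f\|_H^2,\qquad
\int_{I^*}f\,dx\leq C|I|^{1-H}\|f\|_H.
\]
By the first inequality and the bound $|\G\phi|\leq\tau$,
\[
\EE\Big[1_{\Omega_0}\int_{B^*}w^2\Big]\leq C\tau^2|B|+C\tau^{1/2}L^2|B|^2
\leq CL^3\tau^2|B|.
\]
By the second one, on $\Omega_0$ the area of $B^*\cap\{|w|>a\}$ is at most
\[
a^{-\gamma}\int_{B^*}f\leq Ca^{-\gamma}|I|^{1-H}\tau^{1/2}L|B|
\leq CL^4\tau^{\gamma_H-\gamma}|B|\leq CL^{-7}|B|.
\]
The Cauchy-Schwarz inequality now gives \eqref{eq:claim}.

\smallskip

\noindent{\it Step 3: The case $H<\frac12$.} We first check that, for $0<h\leq1$,
\begin{align}
1_{\Omega_0}\int_{t_0}^{t_B}\|\delta_hf\|_{L^2}^2dt&\leq Ch^{1-2H}L^2|B|^2,
\label{eq:incf}\\
\EE\Big[1_{\Omega_0}\int_{t_0}^{t_B}\|\delta_hw\|_{L^2}^2dt\Big]
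&\leq Ch^{2H}L^2|B|^2.\label{eq:incw}
\end{align}
The first bound follows from Plancherel's identity and
$|e^{ih\xi}-1|^2\leq C|h\xi|^{1-2H}$. For the second, Lemma \ref{lem:kernel} gives
$\|\delta_hG_s\|_{L^1}\leq Ch^Hs^{-H/2}$. So $\G\phi$ contributes at most
$Ch^{2H}|I|\tau^{3-H}\leq Ch^{2H}|B|^2$. By \eqref{eq:prod} and the same lemma,
$\tilde w$ contributes at most
\[
Ch^{2H}\,\EE\int_{t_0}^S\left(\|f\|_{L^2}^2+\|f\|_H^2\right)dt.
\]
The Sobolev inequality $\|f\|_{L^{1/H}}\leq C\|f\|_H$ (see \cite[Thm.~6.5]{hitch})
gives $\int_{I^*}f^2\leq C\|f\|_H^2$. Outside $I^*$ we use \eqref{eq:tail} and the
bound $f^2\leq C|w|$, which holds because $\sigma$ is bounded and $\gamma>\frac12$.
This proves \eqref{eq:incw}.

Let $\eps=2^ja$ with $j\geq1$ and $\eps\leq2\tau^{H/4}$, and put
$h_\eps=(L\eps)^{1/H}\leq C\tau^{1/8}$. Let $C_0$ be the constant of Lemma
\ref{lem:weier}, and let $c_0>0$ be a small constant depending only on $\gamma$. We
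call $(t,x)\in B^*$ \emph{regular} if:
\begin{itemize}
\item[(R1)] $\osc(v(t);[x,x+h_\eps])\geq C_0\eps$;
\item[(R2)] $\osc(v(t);J)\leq c_0\eps$ for every interval $J\subset[x,x+h_\eps]$ of
length $(\eps/L)^{1/H}$.
\end{itemize}
A given point fails to be regular with probability at most $C_ML^{-M}$, for every
$M$. For (R1), apply Lemma \ref{lem:osc} with $r=C_0/L$, noting that
$h_\eps^{c_1}\leq CL^{-2}$. For (R2), \eqref{eq:holder} and Kolmogorov's criterion
give $\|\osc(v(t);J)\|_p\leq C_p|J|^H$ for every $p$. It then suffices to apply
Markov's inequality to $CL^{2/H}$ intervals of length $2(\eps/L)^{1/H}$.

Suppose that $(t,x)$ is regular and that $d=w(t,x)$ satisfies $\eps/2<|d|\leq\eps$.
Put $\Delta_d(\cdot)=\sigma(\cdot+d)-\sigma(\cdot)$. By (R1), the intermediate value
theorem and Lemma \ref{lem:weier}(ii), the inequality
\[
|\Delta_d(v(t,x+h))-\Delta_d(v(t,x))|\geq c\,\eps^\gamma
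\]
holds for some $h\in[0,h_\eps]$. By (R2) and Lemma \ref{lem:weier}(i), it holds with
$c/2$ on a subinterval of $[0,h_\eps]$ of length $L^{-2/H}h_\eps\geq L^{-8}h_\eps$,
provided that $c_0$ is small enough. The difference on the left differs from
$\delta_hf(t,x)$ by at most $C|\delta_hw(t,x)|^{\hat\gamma}$. For such $h$, then,
either $|\delta_hf|\geq c\eps^\gamma$ or $|\delta_hw|\geq c\eps^{\gamma\vee1}$. It
follows that
\[
1\leq\frac{CL^8}{h_\eps}\int_0^{h_\eps}\left(\eps^{-2\gamma}|\delta_hf(t,x)|^2
+\eps^{-2(\gamma\vee1)}|\delta_hw(t,x)|^2\right)dh.
\]
Since $0<\theta<1$, both $\eps^{-2\gamma}h_\eps^{1-2H}$ and
$\eps^{-2(\gamma\vee1)}h_\eps^{2H}$ are at most $L^2\eps^{-2\bar\gamma}$. Integrating
over $B^*$ and using \eqref{eq:incf} and \eqref{eq:incw}, we find
\[
\EE\Big[1_{\Omega_0}\int_{B^*}1_{\{\eps/2<|w|\leq\eps\}}\Big]
\leq CL^{12}\eps^{-2\bar\gamma}|B|^2+C_ML^{-M}|B|.
\]
Multiply by $\eps$ and sum over $j$, with $M\geq2+1/\eta$. As $2\bar\gamma>1$, the
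values $a<|w|\leq\tau^{H/4}$ contribute to \eqref{eq:claim} at most
\[
CL^{12}a^{1-2\bar\gamma}|B|^2+Ca|B|
\leq C\big(L^{16}\tau^{\frac32-2\bar\gamma}+1\big)a|B|\leq Ca|B|.
\]
Here we used $\frac32-2\bar\gamma=2(\gamma_H-\gamma)\geq16\eta$.

Finally, $w(t_0)=0$ and \eqref{eq:holder} give $\|w(t,x)\|_p\leq C_p\tau^{H/2}$ on
$B^*$. Hence $\EE[|w|1_{\{|w|>\tau^{H/4}\}}]\leq C_p\tau^{pH/4}\leq Ca$ for large $p$.
This completes the proof of \eqref{eq:claim}.
\end{proof}

\subsection{Induction on scales}

For $m\geq1$, let $\phi_m(t)=(-1)^{\lfloor2^mt\rfloor}$. Given a box $B$, define
\[
w_B=u^{\phi_m1_B}-v,\qquad X_B=\int_\R w_B(t_B,x)\,dx,\qquad
S_B=\|w_B(t_B)\|_{L^1}.
\]

\begin{proposition}\label{prop:cut}
There are $C,c>0$, independent of $m$, with the following property. If an
admissible box $B$ of duration $\tau$ is cut, in time or in space, into two
admissible halves $B_1$ and $B_2$, then
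\[
\EE|X_B|\geq\EE|X_{B_1}|+\EE|X_{B_2}|-C\tau^c|B|.
\]
\end{proposition}

\begin{proof}
Since $\EE|X_{B_i}|\leq|B_i|$, we may assume that $\tau$ is small.

\smallskip

\noindent{\it Step 1: A cut in time.} Let $B_1$ be the earlier half, and let $\EE_1$
be the conditional expectation given $\F_{t_{B_1}}$. At time $t_{B_1}$, we have
$w_B=w_{B_1}$ and $w_{B_2}=0$, by \eqref{eq:c1}. From \eqref{eq:mass} and the bound
$\EE_1|X_{B_2}|\leq|B_2|$,
\[
\EE_1|X_B|\geq|X_{B_1}|-|B_2|\geq|X_{B_1}|+\EE_1|X_{B_2}|-2|B_2|.
\]
From \eqref{eq:c2} and the bound $|X_{B_1}|\leq S_{B_1}$,
\[
\EE_1|X_B|\geq\EE_1|X_{B_2}|-S_{B_1}\geq|X_{B_1}|+\EE_1|X_{B_2}|-2S_{B_1}.
\]
The loss is therefore at most $2\EE[S_{B_1}\wedge|B_2|]$, which is at most $C|B|/L$
by Proposition \ref{prop:ext}.

\smallskip

\noindent{\it Step 2: A cut in space.} Let $B_i=[t_0,t_B)\times I_i$. The cut
divides $\R$ into two half-lines $J_1\supset I_1$ and $J_2\supset I_2$. By
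\eqref{eq:c1}, at time $t_B$,
\[
\EE\int_{J_i}|w_B-w_{B_i}|\,dx+\EE\int_{\R\setminus J_i}|w_{B_i}|\,dx
\leq C\tau^{3/2}\leq C|B|/L.
\]
Hence $\EE|X_B-X_{B_1}-X_{B_2}|\leq C|B|/L$. Since
$|x+y|\geq|x|+|y|-2(|x|\wedge|y|)$, it remains to prove that
\begin{equation}\label{eq:min}
\EE[S_{B_1}\wedge S_{B_2}]\leq C\tau^c|B|.
\end{equation}

Let $\bar w_i=u^{1_{B_i}}-u^{-1_{B_i}}$. The family is ordered, so
$|w_{B_i}|\leq\bar w_i$. Also, $\EE\bar w_i=2\G1_{B_i}\leq2\tau$. Choose
$\psi_i\in C_0^\infty(I_i)$ with $0\leq\psi_i\leq1$ and $|\psi_i''|\leq C/\tau$, equal
to $1$ on $I_i$ except within distance $\sqrt\tau$ of its endpoints. For
$t\in[t_0,t_B]$, put
\[
Y_i(t)=\int_\R\bar w_i(t,x)\psi_i(x)dx+2|I_i|(t_B-t)+|B|.
\]
Then $Y_i\geq|B|$, $Y_i(t_0)=2|B|$, and
\begin{equation}\label{eq:SY}
\EE(S_{B_i}-Y_i(t_B))^+\leq\EE\int_\R\bar w_i(t_B)(1-\psi_i)\,dx\leq C\tau^{3/2}.
\end{equation}
The weak form of the equation gives $dY_i=dN_i+b_i\,dt$. Here $N_i$ is a square
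integrable stochastic integral whose integrand is supported in $I_i$, and
$b_i^+\leq\frac12\int\bar w_i|\psi_i''|dx$. In particular,
$\EE\int b_i^+dt\leq C\tau^{3/2}$.

To remove the positive part of the drift, set
$e_i(t)=\exp(-\int_{t_0}^tb_i^+/Y_i\,ds)$ and $\tilde Y_i=e_iY_i$. Then
\[
d\tilde Y_i=e_i(dN_i-b_i^-dt),\qquad
d(Y_i-\tilde Y_i)=(1-e_i)(dN_i-b_i^-dt)+b_i^+dt.
\]
Thus $Y_i-\tilde Y_i$ is non-negative, with mean at most $C\tau^{3/2}$.

By Lemma \ref{lem:angle}, the instantaneous correlation of $N_1$ and $N_2$ is at
most some $\rho\in(0,1)$. Let $\alpha=1/(1+\rho)>\frac12$, and let $s_i^2dt$ be the
bracket of $\log\tilde Y_i$. By It\^o's formula, the drift of
$(\tilde Y_1\tilde Y_2)^\alpha$ is at most
\[
\frac\alpha2(\tilde Y_1\tilde Y_2)^\alpha
\left[-(1-\alpha)(s_1^2+s_2^2)+2\alpha\rho\,s_1s_2\right]\leq0.
\]
So this positive process is a supermartingale, and
$V=\tilde Y_1(t_B)\wedge\tilde Y_2(t_B)$ satisfies
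$\EE V^{2\alpha}\leq(2|B|)^{2\alpha}$. We now use \eqref{eq:SY} and Proposition
\ref{prop:ext}, and distinguish whether or not $V\leq\sqrt L\,|B|$:
\begin{align*}
\EE[S_{B_1}\wedge S_{B_2}]&\leq\EE[S_{B_1}\wedge V]+C\tau^{3/2}\\
&\leq\sqrt L\;\EE[S_{B_1}\wedge|B|]+\EE\big[V1_{\{V>\sqrt L|B|\}}\big]+C\tau^{3/2}\\
&\leq C\big(L^{-1/2}+L^{\frac12-\alpha}\big)|B|.
\end{align*}
This proves \eqref{eq:min}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $\ell_k=2^{-\lfloor k(\frac12-\eta)\rfloor}$, so that $\ell_{k+1}$ equals $\ell_k$
or $\ell_k/2$. Boxes of duration $2^{-k}$ and width $\ell_k$ or $\ell_{k+1}$ are
admissible. Let $B_0=[1,1+2^{-k_0})\times[0,\ell_{k_0})$ and $m>k_0$. For
$k=k_0,\dots,m-1$, cut every box in space if $\ell_{k+1}<\ell_k$, and then cut every
box in time.

On each of the final boxes $B$, the function $\phi_m$ is constant. Hence
$\EE|X_B|\geq|\EE X_B|=|B|$, by \eqref{eq:mass}. Adding up the losses given by
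Proposition \ref{prop:cut}, we obtain
\[
\EE\|w_{B_0}(t_{B_0})\|_{L^1}\geq\EE|X_{B_0}|
\geq|B_0|\Big(1-C\sum_{k\geq k_0}2^{-ck}\Big)\geq\frac{|B_0|}2
\]
for all $m>k_0$, once $k_0$ has been fixed large enough.

As $m\to\infty$, $\G(\phi_m1_{B_0})\to0$ pointwise. By Lemma \ref{lem:compact}, a
subsequence of $(W,u^{\phi_m1_{B_0}},v)$ converges in law to a triple $(W,u,v)$ in
which $u$ and $v$ both solve \eqref{she}. By \eqref{eq:holder},
$\EE|w_{B_0}(t_{B_0},x)|$ converges to $\EE|(u-v)(t_{B_0},x)|$ for every $x$. By
\eqref{eq:c1}, it is dominated by the integrable function $\G1_{B_0}(t_{B_0},x)$.
Therefore
\[
\EE\|u(t_{B_0})-v(t_{B_0})\|_{L^1}\geq|B_0|/2>0,
\]
and the two solutions are different.
\end{proof}

\appendix

\section{Auxiliary results}

We gather here the deterministic estimates used above. The first two concern the
heat kernel and the space $\H$, and the other two concern the coefficient.

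\begin{lemma}\label{lem:kernel}
Let $t,r\in(0,T]$ and $|h|\leq1$. Let $(k,q)$ be one of the pairs
\[
(G_t,1),\qquad\big(\delta_hG_t,\,1\wedge(h^2/t)\big),\qquad
\big(G_{t+r}-G_t,\,1\wedge(r^2/t^2)\big).
\]
Then
\[
\|k\|_{L^1}^2\leq Cq,\qquad\int_\R e^{|x|}k^2dx\leq Cq\,t^{-1/2},\qquad
\int_\R e^{|x|}\Lambda k\,dx\leq Cq\,t^{H-1}.
\]
\end{lemma}

\begin{proof}
Estimate each difference either by the triangle inequality or as the integral of a
derivative. This gives, for $j=0,1$,
\[
\|e^{|\cdot|}\partial_x^jk\|_{L^1}+\sqrt t\,\|\partial_x^jk\|_{L^\infty}
\leq C\sqrt q\,t^{-j/2}.
\]
The first two bounds follow. We also get
$\int e^{|x|}|\delta_ak|^2dx\leq Cq\,t^{-1/2}(1\wedge(a^2/t))$ for $|a|\leq1$, which
yields the third bound when $H\leq\frac12$. When $H>\frac12$, splitting the
convolution at distance $\sqrt t$ shows that
$|k|*|\cdot|^{2H-2}\leq C\sqrt q\,t^{H-1}$.
\end{proof}

\begin{lemma}\label{lem:angle}
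There is $\rho=\rho(H)\in(0,1)$ such that
$|\langle f_1,f_2\rangle_H|\leq\rho\|f_1\|_H\|f_2\|_H$ whenever
$f_1,f_2\in\H\cap L^2(\R)$ are supported in $(-\infty,x_0]$ and $[x_0,\infty)$,
respectively.
\end{lemma}

\begin{proof}
The Hilbert transform is bounded on $L^2(|\xi|^ad\xi)$ for $|a|<1$, by a theorem of
Hardy and Littlewood \cite{HL}. Hence multiplication by the indicator of a
half-line is bounded for $\|\cdot\|_H$. So $\|f_1\|_H\leq C\|f_1+sf_2\|_H$ for all
$s\in\R$, with some $C>1$. Minimizing over $s$ gives the result with
$\rho^2=1-C^{-2}$.
\end{proof}

\begin{lemma}\label{lem:moll}
Let $\sigma\in\C^\gamma$, $\eps\in(0,1]$ and $r_\eps=\sigma-\sigma_\eps$. Then
\begin{equation}\label{eq:moll1}
|\sigma_\eps'|\leq C\eps^{\hat\gamma-1},\qquad|r_\eps|\leq C\eps^\gamma,\qquad
|\delta_br_\eps|\leq C\eps^\gamma\big(1\wedge(|b|/\eps)\big)^{\hat\gamma}.
\end{equation}
Moreover, if $\alpha,\beta\in[0,1]$ and $\alpha+\beta\geq\gamma$, then for all
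$a,b\in\R$,
\begin{equation}\label{eq:moll2}
|\delta_a\delta_b\sigma_\eps|\leq C\eps^\gamma(|a|/\eps)^\alpha(|b|/\eps)^\beta(1+|b|).
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:moll1}, as well as $|\sigma_\eps''|\leq C\eps^{\gamma-2}$, are
the usual estimates for convolution with an even mollifier. Let $p\leq q$ be the
numbers $|a|/\eps$ and $|b|/\eps$ in increasing order. Then
\[
\eps^{-\gamma}|\delta_a\delta_b\sigma_\eps|\leq C\begin{cases}
pq, & q\leq1,\\
(p\wedge p^\gamma)(1+|b|), & q>1,\ \gamma\leq1,\\
pq^{\gamma-1}, & q>1,\ \gamma>1.
\end{cases}
\]
In its own range, each of $pq$, $p\wedge p^\gamma$ and $pq^{\gamma-1}$ is bounded by
both $p^\alpha q^\beta$ and $p^\beta q^\alpha$.
\end{proof}

It is classical that the function \eqref{eq:weier} belongs to $\C^\gamma$ for
$\gamma\in(0,2)\setminus\{1\}$. The last lemma shows that it has no more regularity
at any point or scale.

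\begin{lemma}\label{lem:weier}
Let $\sigma$ be given by \eqref{eq:weier}. For $0<|d|\leq1$, put
$\Delta_d=\sigma(\cdot+d)-\sigma$. There are $C,C_0,c>0$, depending only on
$\gamma$, such that:
\begin{itemize}
\item[(i)] $|\Delta_d(a)-\Delta_d(b)|\leq C|d|^\gamma(|a-b|/|d|)^{\hat\gamma}$ for all
$a,b\in\R$.
\item[(ii)] $\osc(\Delta_d;J)\geq c|d|^\gamma$ for every interval $J$ of length at
least $C_0|d|$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the H\"older continuity of $\sigma$ if $\gamma<1$, and follows from
$|\Delta_d'|\leq C|d|^{\gamma-1}$ if $\gamma>1$.

For (ii), let $a$ be the center of $J$, and choose $j\geq0$ with
$\frac12<2^j|d|\leq1$. Let $\Theta$ be a Schwartz function whose Fourier transform
is supported in $(\frac12,2)$ and equals $1$ at $\xi=1$. Only the $j$-th term of
\eqref{eq:weier} contributes to the following integral:
\[
\Big|\int_\R\big(\Delta_d(a+2^{-j}s)-\Delta_d(a)\big)\Theta(s)\,ds\Big|
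=2^{-j\gamma}|\sin(2^{j-1}d)|\geq\sin(\tfrac14)\,|d|^\gamma.
\]
By (i), the part of the integral over $|s|>C_0/4$ is at most half of the right-hand
side when $C_0$ is large. The remaining part is at most
$\|\Theta\|_{L^1}\osc(\Delta_d;J)$.
\end{proof}

\end{document}
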